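\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rb}{{\rm b}}
\newcommand{\rw}{{\rm w}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\sT}{\mathsf T}
\newcommand{\sP}{\mathsf P}
\newcommand{\su}{\mathsf u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}

\title[Fluctuations of a stationary growth process]{Gaussian space-time fluctuations of a stationary $(2+1)$-dimensional growth process}
\author{Claude}
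\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the bead dynamics on lozenge tilings, a growth process of the anisotropic KPZ class with upward and downward jump rates $p$ and $q$, started from a Gibbs measure. The variance of the height change at a site was known to be $O(\log t)$. For every non-extremal slope and all rates, we prove that the height change is asymptotically Gaussian, with variance $\pi^{-2}\log t$ if $p\ne q$ and $(2\pi^2)^{-1}\log t$ if $p=q$.

More generally, we find the joint limit law of the heights at arbitrary space-time points. To logarithmic order, it is that of the Edwards--Wilkinson equation in a frame moving along the characteristic. In particular, slow decorrelation holds, with dynamic exponent $2$. No exact formula for the dynamics is used.
\end{abstract}

\maketitle

\section{Introduction}

A good guide to our results is the stationary asymmetric exclusion process on $\Z$. There, the height change at a fixed site is, to leading order, the increment of the initial profile between that site and the foot of the characteristic line. It is therefore Gaussian and of order $t^{1/2}$, unless the characteristic speed vanishes \cite{FF}. Along the characteristic, the order drops to $t^{1/3}$ \cite{BS}.

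This work establishes the corresponding picture for a two-dimensional interface. The interface is the height function of a lozenge tiling of the plane. Horizontal lozenges, called beads, jump along their columns, with rate $p$ to each available position above and with rate $q$ to each available position below. The totally asymmetric process is due to Borodin and Ferrari \cite{BF}. Toninelli \cite{T} introduced the general one and proved that the Gibbs measures $\pi_\rho$ are stationary.

The following was known about $Q_x(t)=h_x(t)-h_x(0)$ in the stationary state. Its fluctuations are smaller than any power of $t$, and are $O(\sqrt{\log t})$ under a condition on the slope \cite[Theorems 3.1 and 3.2]{T}. Chhita, Ferrari and Toninelli \cite{CFT} removed that condition and obtained $\Var Q_x(t)=O(\log t)$ for all slopes. In \cite{T} this order was conjectured to be optimal. We know of no earlier proof of a matching lower bound or of a limit law.

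Our first result, Theorem \ref{th:one}, gives both, in every space-time direction:
\[
\Var\big(h_x(t)-h_0(0)\big)\sim\frac1{\pi^2}\log\big(|x+vt|+\sqrt t\,\big),
\]
and the fluctuations are Gaussian. The vector $v$ is explicit and vanishes only when $p=q$. Theorem \ref{th:multi} gives the joint law at any finite number of space-time points.

A word about the proof. We show that fluctuations on a scale $s\gg\sqrt t$ are translated rigidly, while those on a scale $s\ll\sqrt t$ forget the past. Two ingredients appear to be new.
\begin{itemize}
\item Condition $\pi_\rho$ on the outside of a box of size $\ell$. Near the centre, the inverse Kasteleyn matrix then changes by at most $\ell^{-1+\eps}$, and its suitably defined gradient by at most $\ell^{-2+\eps}$, in mean square on an event of high probability (Proposition \ref{pr:kernel}). This replaces the equivalence of ensembles in a multi-scale argument like that of Gon\c calves and Jara \cite{GJ}.
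\item Without reversibility, Dirichlet form estimates control correlations only on average over time. We obtain a bound at each fixed time by counting the information per unit area that can survive (Proposition \ref{pr:memory}).
\end{itemize}
We also use Wilson's contraction argument \cite{Wilson}, and a conditional version of the identity by which Chhita and Ferrari \cite{CF} computed the growth speed.

\subsection{The anisotropic KPZ class}
Wolf \cite{Wolf} predicted that models in this class behave at large scales like the Edwards--Wilkinson equation. For the stationary bead dynamics, this expectation is stated in \cite{CFT}.

For $pq=0$ and one special initial condition, Gaussian limits were proved in \cite{BF} from determinantal formulas. Those formulas hold along space-like paths only, and are not available when $pq>0$. Slow decorrelation along characteristics, known in one dimension \cite{Fer}, was conjectured in \cite{BF}; see the discussion in \cite{BCF}. Theorem \ref{th:slow} proves it for the stationary process. Edwards--Wilkinson covariances were derived in \cite{BCT,BCF} for Gaussian degenerations of a related particle system. For a reversible Brownian version of the bead dynamics, the diffusivity was recently computed in \cite{CGT}.

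The anisotropic KPZ equation is logarithmically superdiffusive \cite{CET}. Such corrections are invisible at the precision of our results, and we do not obtain a scaling limit for fluctuations of order one. Nor do we treat the square lattice, where Wilson's argument fails \cite{LT}.

\section{The bead dynamics and its stationary states}

\subsection{Configurations and height function}
The honeycomb lattice $\mathcal H$ has vertices $\rw_x,\rb_x$, with $x=(n,m)\in\Z^2$. The vertex $\rb_x$ is joined to $\rw_{x+a_i}$ by an edge of type $i$, where
\[
a_1=(1,0),\qquad a_2=(1,1),\qquad a_3=(0,0).
\]
The three types are south-east, north-east and horizontal. Given a dimer covering $\sigma$, let $\delta^i_x$ be the occupation variable of this edge. If $\delta^3_{(n,m)}=1$, there is a \emph{bead} in column $n$ at position $m$.

The face $x=(n,m)$ is the hexagon between the horizontal edges $(n,m)$ and $(n,m+1)$. Its left and right corners are $\rb_{x-a_1}$ and $\rw_{x+a_2}$. Put $e_1=(-1,-1)$, $e_2=(1,0)$, $e_3=(0,1)$. The height function of \cite{T} is given by
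\begin{equation}\label{eq:height}
h_{x+e_1}-h_x=\delta^1_{x-e_2},\qquad h_x-h_{x-e_2}=\delta^2_{x-e_2},\qquad h_x-h_{x-e_3}=\delta^3_x-1 .
\end{equation}
The beads sit at $z(n,i)=\min\{m:h_{(n,m)}+m\ge i\}$, and the only constraint is the interlacing $z(n+1,i)\le z(n,i)<z(n+1,i+1)$. With the other beads fixed, the range of bead $(n,i)$ is thus
\begin{equation}\label{eq:range}
\max(z_i^+,z_i^-)\le z(n,i)\le\min(z^+_{i+1},z^-_{i+1})-1,
\end{equation}
where $z^+_i=z(n+1,i)$ and $z^-_i=z(n-1,i-1)+1$.

We write $|\cdot|$ for the sup norm. A \emph{rectangle} is a product of two intervals of faces, and $B_\ell=\{x:|x|\le\ell\}$. For a rectangle $B$, let $\cF_B$ be generated by the edges that are not sides of faces of $B$. Let $E_B$ be the uniform average over the coverings that agree with the given one on those edges.

\subsection{Gibbs measures}
Fix $\rho_1,\rho_2,\rho_3>0$ with sum $1$. Let $\pi_\rho$ be the ergodic Gibbs measure with these dimer densities, so that $\pi_\rho(\cdot\,|\cF_B)=E_B$. Constants $C,c$ may depend on $\rho$ and on parameters such as $\eps$, but never on $p,q$.

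Set $k_i=\sin(\pi\rho_i)/\sin(\pi\rho_3)$, so that $k_3=1$, and $K(\rb_x,\rw_{x+a_i})=k_i$. Define
\begin{equation}\label{eq:Gamma}
P(\theta)=\sum_ik_ie^{i\theta\cdot a_i},\qquad
K^{-1}(\rw_x,\rb_y)=\Gamma(x-y),\qquad
\Gamma(x)=\int_{[-\pi,\pi]^2}\frac{e^{i\theta\cdot x}}{P(\theta)}\frac{d\theta}{4\pi^2}.
\end{equation}
We use the following facts \cite{KOS,K}. Distinct edges $\rb^j\rw^j$ are all occupied with probability
\begin{equation}\label{eq:det}
\prod_jK(\rb^j,\rw^j)\,\det\big(K^{-1}(\rw^i,\rb^j)\big)_{i,j}.
\end{equation}
Modulo $2\pi\Z^2$, $P$ has two zeros $\pm\theta^*$, both simple, and $|\Gamma(x)|\le C/(1+|x|)$. The numbers $\zeta_j=k_je^{i\theta^*\cdot a_j}$, $j=1,2$, are not real and satisfy $1+\zeta_1+\zeta_2=0$. The beads of one column form a determinantal process whose kernel $\sP(m,m')=\Gamma(0,m-m')$ is an orthogonal projection. Finally,
\begin{equation}\label{eq:static}
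\Var_{\pi_\rho}(h_x-h_y)=(\pi^{-2}+o(1))\log|x-y|\qquad\text{as }|x-y|\to\infty .
\end{equation}
The logarithmic law, with a coefficient independent of the direction, is in \cite{KOS}. The value $\pi^{-2}$ can be read off on a column \cite[Section 6.3]{K}.

The distance $\Delta_x$ between the beads just above and just below the face $x$ has exponential tails \cite[Lemma A.1]{T}.

\subsection{The dynamics}
Each horizontal edge carries independent Poisson clocks of rates $p$ and $q$. When the first (second) rings, the nearest bead below (above) jumps to this edge, provided that the edge is empty and \eqref{eq:range} allows it. The height of a face decreases by one when a bead crosses it upward, and increases by one when a bead crosses it downward. After a change of time unit, $p+q=1$.

By \cite[Theorem 2.4]{T}, the process $\sigma_t$ started from $\pi_\rho$ is well defined and stationary. We denote its expectation by $\E$, fix $h_0(0)=0$, and put $\bar h_x(t)=h_x(t)-\E h_x(t)$. Let $j^\uparrow_x,j^\downarrow_x\le\Delta_x$ be the numbers of allowed upward and downward jumps across $x$. The drift of $h_x$ is $qj_x^\downarrow-pj_x^\uparrow$, and \cite{T,CF}
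\[
\pi_\rho(j^\uparrow_x)=\pi_\rho(j^\downarrow_x)=J=\frac1\pi\frac{\sin(\pi\rho_1)\sin(\pi\rho_2)}{\sin(\pi(\rho_1+\rho_2))}.
\]

\section{Interface fluctuations}

Since $\partial_{\rho_1}J=k_2^2$ and $\partial_{\rho_2}J=k_1^2$, the characteristics are the lines $x+vt=\text{const}$, where
\[
v=(q-p)(k_2^2\,e_1+k_1^2\,e_2).
\]
We measure the separation of space-time points by
\[
d\big((x,t),(x',t')\big)=1+|x-x'+v(t-t')|+|t-t'|^{1/2}.
\]

\begin{theorem}\label{th:one}
For every non-extremal slope and all $p,q$, as $d=d((x,t),(0,0))\to\infty$,
\[
\Var\big(h_x(t)-h_0(0)\big)\sim\frac{\log d}{\pi^2},\qquad
\frac{\bar h_x(t)-\bar h_0(0)}{\sqrt{\pi^{-2}\log d}}\Longrightarrow\mathcal N(0,1).
\]
In particular $Q_x(t)$ satisfies a central limit theorem, and
\[
\lim_{t\to\infty}\frac{\Var Q_x(t)}{\log t}=
\begin{cases}1/\pi^2&\text{if }p\ne q,\\ 1/(2\pi^2)&\text{if }p=q.\end{cases}
\]
\end{theorem}

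This is the two-point case, with $L=d$, of the next result.

\begin{theorem}\label{th:multi}
Let a fixed number of points $(x_i,t_i)\in\Z^2\times[0,\infty)$ depend on $L\to\infty$ in such a way that
\[
\frac{\log d((x_i,t_i),(x_j,t_j))}{\log L}\longrightarrow\kappa_{ij}\in[0,\infty).
\]
If $\sum_ic_i=0$, then $(\log L)^{-1/2}\sum_ic_i\bar h_{x_i}(t_i)$ converges in law, and its variance converges, to a centred Gaussian of variance
\[
-\frac1{2\pi^2}\sum_{i,j}c_ic_j\kappa_{ij}.
\]
\end{theorem}

\begin{remark}
The rates may depend on $L$. For instance, if $|p-q|=t^{-a}$ with $a>0$, then $\Var Q_x(t)\sim\pi^{-2}\max(1-a,\frac12)\log t$.
\end{remark}

To state slow decorrelation, fix a smooth probability density $\psi$ supported in $[-1,1]^2$. For $s\ge1$, put $\varphi_s(x)=s^{-2}\int_{[0,1]^2}\psi((x+u)/s)\,du$. Then $\sum_{x\in\Z^2}\varphi_s(x-y)=1$ for every $y\in\R^2$. The height averaged on scale $s$, in the moving frame, is
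\[
H^s(y,t)=\sum_x\varphi_s(x+vt-y)\,\bar h_x(t).
\]

\begin{theorem}\label{th:slow}
For every $\eps>0$ there is $C$ such that, for $s\ge2$, $y\in\R^2$ and $0\le t\le s^2$,
\[
\|H^s(y,t)-H^s(y,0)\|_2\le C\,s^{\eps}\,\frac{\sqrt t}{s}.
\]
\end{theorem}

Theorem \ref{th:slow} is proved in Section \ref{sec:slow}, and Theorem \ref{th:multi} in Section \ref{sec:proof}.

\section{Dynamics on long tori}

\subsection{The transfer matrix}\label{sec:transfer}
Let $A(\vartheta)=k_1+k_2e^{i\vartheta}$. Then $|A|>1$ exactly on $|\vartheta|<\pi(1-\rho_3)$, and $\log|A|$ has simple zeros at the two endpoints. Let $\Theta_N=\frac{2\pi}N\Z\cap(-\pi,\pi]$, and take only those large $N$ for which $\Theta_N$ avoids the endpoints. The number $\nu$ of $\vartheta\in\Theta_N$ with $|A(\vartheta)|>1$ is odd.

Periodize $\mathcal H$ by $Me_2$ and $Ne_3$. Let $\mu$ be the law on coverings with $N-\nu$ beads per column in which a dimer of type $i$ has weight $k_i$. Its conditional expectation given $\cF_B$ is again $E_B$.

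Let $\eta_n$ be the set of \emph{holes}, that is bead-free positions, of column $n$. From one column to the next, each hole moves by $0$ or $1$, with weight $k_1$ or $k_2$, and holes do not collide. The transfer matrix $\sT_j$ for $j$ holes is therefore the $j$-th exterior power of $k_1+k_2\mathsf S$. Here $\mathsf S$ is the cyclic shift, periodic for odd $j$ and antiperiodic for even $j$. So $\sT_j$ is normal. Its eigenvalues are the products of $A$ over $j$ distinct points of $\Theta_N$ ($j$ odd) or of $\Theta_N+\pi/N$ ($j$ even).

The matrix $\sT=\sT_\nu$ has a unique eigenvalue of largest modulus,
\[
\lambda=\prod_{\vartheta\in\Theta_N}\max(1,|A(\vartheta)|).
\]
Its unit eigenvector $\Omega$, both left and right, is a Vandermonde determinant and can be taken positive. As $M\to\infty$, the law of $(\eta_0,\dots,\eta_n)$ tends to $\lambda^{-n}\Omega(\eta_0)\prod_j\sT(\eta_{j-1},\eta_j)\Omega(\eta_n)$. By Wick's theorem, the local statistics of this chain are given by \eqref{eq:det}, with the $\theta_2$-integral in \eqref{eq:Gamma} replaced by its Riemann sum over $\Theta_N$.

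Hence $\mu$ converges locally to $\pi_\rho$ \emph{in the torus limit}. By this we always mean that $M\to\infty$ along factorials, and then $N\to\infty$.

For fixed $\ell$, let $Y$ consist of the $\eta_n$ with $n\in2\ell\Z$ and of the $M$ height increments along the row $m=0$. Define $Y'$ in the same way with $n\in\ell+2\ell\Z$.

\begin{lemma}\label{le:info}
In the torus limit, the mutual information satisfies $\limsup I(Y;Y')/(MN)\le C\ell^{-2}$.
\end{lemma}

\begin{proof}
The increments along the row contribute at most $2M\log2$. The mutual information between the two families of columns is at most the relative entropy of the law of $(\eta_{j\ell})_j$ with respect to any product measure. Take the product of copies of $\Omega^2$, and put
\[
R(\eta,\eta')=\frac{\sT^\ell(\eta,\eta')}{\lambda^\ell\,\Omega(\eta)\Omega(\eta')}.
\]
That relative entropy is $(M/\ell)\,\mu[\log R(\eta_0,\eta_\ell)]-\log(\lambda^{-M}\Tr\sT^M)$, and the last term vanishes as $M\to\infty$. Moreover $\mu[\log R]\le\log\mu[R]$, and by normality
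\[
\lim_{M\to\infty}\mu[R]=\lambda^{-2\ell}\Tr\big(\sT^\ell\sT^{*\ell}\big)\le\prod_{\vartheta\in\Theta_N}\big(1+e^{-2\ell|\log|A(\vartheta)||}\big)\le e^{C(1+N/\ell)}.\qedhere
\]
\end{proof}

\subsection{Stationarity and passage to the plane}
The measure $\mu$ is stationary, as in \cite[Proposition 4.1]{T}. Indeed, let $S_n=\sum_{i=1}^{N-\nu}z(n,i)$. By \eqref{eq:range} and the identity $\max(a,b)+\min(a,b)=a+b$, the numbers of allowed upward and downward jumps in column $n$ differ by $S_{n+1}+S_{n-1}-2S_n$. These differences add up to zero, and jumps preserve the weight.

Write $P_t$ for the semigroup and $\cD$ for the Dirichlet form:
\[
\cD(G)=\frac12\sum_{\{\sigma,\sigma'\}}\mu(\sigma)\big(G(\sigma')-G(\sigma)\big)^2,
\]
where the sum is over unordered pairs that differ by one jump. Let $\cD_B$ be the contribution of the jumps that cross only faces of $B$.

\begin{lemma}\label{le:limit}
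Fix a finite set of edges and a time $t$. In the torus limit, the law of the stationary trajectory of these edges on $[0,t]$ converges in total variation to the corresponding law in the plane.
\end{lemma}

\begin{proof}
This is the argument of \cite[Sections 7 and 8.1]{T}. Couple the initial conditions so that they agree in $B_R$ with probability tending to one, and use the same clocks there. By \cite[Lemma 7.3]{T}, with probability tending to one as $R\to\infty$, all gaps of the planar process that meet $B_R$ stay below $C\log R$ up to time $t$. A new discrepancy then needs an older one and a clock ring, both within distance $C\log R$. To reach the given edges, it needs a time-ordered chain of $n\ge cR/\log R$ such rings. The probability of this is at most $\sum_{n\ge cR/\log R}(C\log R)^{2n}t^n/n!$, which tends to zero.
\end{proof}

\subsection{A spectral gap and its consequence}
The next lemma is Wilson's argument \cite{Wilson}, written for beads.

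\begin{lemma}\label{le:gap}
Let $B$ be a rectangle of $w$ columns that misses at least one row and one column of the torus. Then $\mu[(G-E_BG)^2]\le Cw^2\cD_B(G)$ for every $G$.
\end{lemma}

\begin{proof}
Lift to the plane and fix the heights outside $B$. This confines each bead to an interval, which is a single point for all but finitely many beads. Consider the chain that resamples each bead at rate one, uniformly on the intersection of this interval with the range \eqref{eq:range}. Its jump rates are at most $1$, so it suffices to show that its spectral gap is at least $cw^{-2}$.

Couple two ordered copies by quantiles, which preserves the order. Let $D_n$ be the expected total difference of the bead positions in column $n$. A resampled bead lies on average at the midpoint of its allowed set. Intersecting with a fixed interval does not increase the differences between the endpoints in \eqref{eq:range}. Summing over the column and using $\max+\min$ as before gives
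\[
\dot D_n\le\tfrac12(D_{n-1}+D_{n+1})-D_n\quad(1\le n\le w),\qquad D_0=D_{w+1}=0 .
\]
Thus $\sum_n\sin(\frac{\pi n}{w+1})D_n$ decays at least at rate $1-\cos\frac\pi{w+1}$. Apply this to the highest and lowest configurations, which enclose all others. The probability of non-coalescence decays at least at that rate, which therefore bounds the gap from below.
\end{proof}

We deduce a bound of Kipnis--Varadhan type \cite{KV} in the plane. From now on, $F_x$ denotes the translate of $F$ by $x$.

\begin{lemma}\label{le:KV}
Let $F\in L^2(\pi_\rho)$ satisfy $E_{B_\ell}F=0$. Let $\phi_u(x)$, $u\le t$, be continuous in $u$ and vanish for $x$ outside a finite set. Then
\[
\Big\|\int_0^t\sum_x\phi_u(x)F_x(\sigma_u)\,du\Big\|_2\le C\ell^2\sqrt t\,\|F\|_2\,\sup_u\|\phi_u\|_{\ell^2}.
\]
\end{lemma}

\begin{proof}
By density and Lemma \ref{le:limit}, we may take $F$ local and work on the torus. Put $V_u=\sum_x\phi_u(x)F_x$. By Lemma \ref{le:gap}, $|\mu(F_xG)|\le C\ell\|F\|_2\,\cD_{x+B_\ell}(G)^{1/2}$. Also $\sum_x\cD_{x+B_\ell}\le C\ell^2\cD$. Hence
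\[
|\mu(V_uG)|\le a\,\cD(G)^{1/2},\qquad a=C\ell^2\|F\|_2\sup_u\|\phi_u\|_{\ell^2}.
\]
Let $G_u=\int_u^tP_{u'-u}V_{u'}\,du'$. The square of the norm to be estimated is $2X$, where $X=\int_0^t\mu(V_uG_u)\,du$. Differentiating $\mu(G_u^2)$ gives $X=\frac12\mu(G_0^2)+\int_0^t\cD(G_u)\,du$. Therefore $X\le a\sqrt{t}\,(\int_0^t\cD(G_u)du)^{1/2}\le a\sqrt{tX}$, that is $X\le a^2t$.
\end{proof}

\section{The Gibbs measure inside a box}

In this section $B=B_\ell$, with $\ell$ large. Given $\cF_B$, let $\cG$ be the graph formed by the sides of the faces of $B$, after deleting the vertices covered by dimers on other edges. Let $K_\cG$ be the restriction of $K$ to $\cG$, and $Z(\cG)$ the weighted partition function. By Kasteleyn's theorem, $|\det K_\cG|=Z(\cG)>0$, and conditional probabilities are given by \eqref{eq:det} with $K_\cG^{-1}$ in place of $K^{-1}$. For $|x|,|y|\le\ell-2$, put
\[
g(x,y)=K_\cG^{-1}(\rw_x,\rb_y)-\Gamma(x-y).
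\]

\subsection{The conditional kernel}
Below, $\|\cdot\|$ is a fixed norm on polynomials of bounded degree.

\begin{proposition}\label{pr:kernel}
Fix $\eps\in(0,1)$ and let $r=\ell^{1-\eps}$. There are an event $\mathcal E\in\cF_B$ with $\pi_\rho(\mathcal E^c)\le C\ell^{-10}$, and $\cF_B$-measurable polynomials $\su_{\alpha\beta}$ on $\R^2\times\R^2$, $\alpha,\beta=\pm1$, of degree at most $D=D(\eps)$, with the following properties. On $\mathcal E$, for $|x|,|y|\le2r$,
\begin{equation}\label{eq:expansion}
g(x,y)=\frac1r\sum_{\alpha,\beta}e^{i\theta^*\cdot(\alpha x-\beta y)}\,\su_{\alpha\beta}\Big(\frac xr,\frac yr\Big)+O(\ell^{-10}).
\end{equation}
Moreover, $U=\max_{\alpha,\beta}\|\su_{\alpha\beta}\|$ satisfies $\pi_\rho(U^2;\mathcal E)\le C\log\ell$.
\end{proposition}

We begin with a crude bound.

\begin{lemma}\label{le:monomer}
$\pi_\rho\big(|K_\cG^{-1}(\rw_x,\rb_y)|\big)\le1$ for $|x|,|y|\le\ell-2$.
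\end{lemma}

\begin{proof}
By Cramer's rule, $|K_\cG^{-1}(\rw_x,\rb_y)|\le Z(\cG\setminus\{\rw_x,\rb_y\})/Z(\cG)$. The right side is a local function, so its mean can be computed in the torus limit.

Its $\mu$-mean is at most $Z'/\Tr\sT^M$. Here $Z'$ is the weight of the coverings of the torus without $\rw_x,\rb_y$ that have $\nu$ holes in the columns away from $B$. Removing a white vertex starts a path of holes, and removing a black vertex ends one. So
\[
Z'=\Tr\big(\sT^{M-j}\,O\,\sT_{\nu\pm1}^{\,j}\,O'\big),
\]
where $j\le2\ell$ is the horizontal distance between $x$ and $y$. The operators $O,O'$ add or remove a hole at a prescribed position, and have norm at most one. As $M\to\infty$, the ratio is therefore at most $(\|\sT_{\nu\pm1}\|/\lambda)^j$.

With the Lipschitz periodic function $\omega=\log\max(1,|A|)$,
\[
\log\frac{\|\sT_{\nu\pm1}\|}{\lambda}\le\sum_{\vartheta\in\Theta_N}\int_\vartheta^{\vartheta+\pi/N}\omega'\ \xrightarrow[N\to\infty]{}\ \frac12\int_{-\pi}^\pi\omega'=0 .\qedhere
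\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:kernel}]
\emph{Step 1: polynomial approximation.} View $g$ as a matrix from white to black vertices. Away from the boundary of $B$, $Kg=0$ and $gK=0$. Let $\tilde g$ equal $g$ for $|x|,|y|\le\ell/2$ and zero otherwise, and put $\gamma=K\tilde gK$. Then $\gamma(x',y')=0$ unless both $x'$ and $y'$ are within distance $2$ of the boundary of $B_{\ell/2}$. By Lemma \ref{le:monomer}, $W=\ell^{-2}\sum|\gamma(x',y')|$ has bounded mean. Set $\mathcal E=\{W\le\ell^{10}\}$.

Since $\tilde g$ has finite support, $\tilde g=K^{-1}\gamma K^{-1}$. Inserting the decomposition of $\Gamma$ from Lemma \ref{le:green}, we get, for $|x|,|y|\le\ell/4$,
\[
g(x,y)=\sum_{\alpha,\beta}e^{i\theta^*\cdot(\alpha x-\beta y)}g_{\alpha\beta}(x,y),\qquad|\nabla^jg_{\alpha\beta}|\le C_jW\ell^{-j},
\]
with $g_{\alpha\beta}$ smooth in real $x,y$. Replace $g_{\alpha\beta}$ by its Taylor polynomial of degree $D$ at the origin, where $\eps(D+1)\ge20$. This defines $\su_{\alpha\beta}$ and gives \eqref{eq:expansion}.

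\emph{Step 2: conditional covariances.} We bound $U$ by using that covariances are quadratic in the kernel. Work on $\mathcal E$ and fix $\alpha,\beta$. As $\zeta_1\notin\R$, there are complex numbers $c_1,c_3$ with $c_3+c_1e^{i\alpha'\theta^*\cdot a_1}=\mathbf 1_{\alpha'=\alpha}$ for $\alpha'=\pm1$. Let
\[
\xi_x=\sum_{i=1,3}\frac{c_i}{k_i}\delta^i_x,\qquad\mathcal K(x,y)=\sum_{i=1,3}c_iK_\cG^{-1}(\rw_{x+a_i},\rb_y).
\]
For $x\neq y$, the bilinear conditional covariance of $\xi_x$ and $\xi_y$ is $-\mathcal K(x,y)\mathcal K(y,x)$. For $x=y$ it is $O(1)$. By \eqref{eq:expansion}, for $|x|,|y|\le r$,
\begin{equation}\label{eq:calK}
\mathcal K(x,y)=\frac1r\sum_{\beta'}e^{i\theta^*\cdot(\alpha x-\beta'y)}\su_{\alpha\beta'}\Big(\frac xr,\frac yr\Big)+O\Big(\frac U{r^2}+\frac1{1+|x-y|}\Big).
\end{equation}
For a smooth $\phi$ supported in $[-1,1]^2$, define
\[
X_\phi=\frac1r\sum_x\phi(x/r)\,e^{-i(\alpha-\beta)\theta^*\cdot x}\,\big(\xi_x-\pi_\rho(\xi_x)\big).
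\]
Unconditional dimer covariances are $O((1+|x-y|)^{-2})$, so $\pi_\rho(|X_\phi|^2)\le C_\phi\log r$.

Insert \eqref{eq:calK} into $\Cov(X_\phi,X_{\phi'}|\cF_B)$. The error terms and the diagonal contribute $O(U^2/r+U+\log r)$. The main term of $\mathcal K(x,y)\mathcal K(y,x)$ is a sum over two signs $\beta',\beta''$. Unless $\beta'=\beta''=\beta$, the summand oscillates in $x$ or $y$ with frequency $\pm2\theta^*\notin2\pi\Z^2$, and contributes $O(U^2/r)$ after summation by parts. The remaining term is a Riemann sum. Thus
\begin{equation}\label{eq:cov}
\Cov(X_\phi,X_{\phi'}|\cF_B)=-\iint\phi(s)\phi'(s')\,\su_{\alpha\beta}(s,s')\,\su_{\alpha\beta}(s',s)\,ds\,ds'+O\Big(\frac{U^2}r+U+\log r\Big).
\end{equation}

\emph{Step 3: conclusion.} Let $\phi,\phi'$ range over the finite family of products of $\psi$ with monomials of degree at most $2D$. Then $\mathsf q\mapsto\max_{\phi,\phi'}|\iint\phi\phi'\mathsf q|$ is a norm on polynomials of degree at most $2D$. A product of non-zero polynomials is non-zero. By compactness, therefore,
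\[
\|\su(s,s')\su(s',s)\|\ge c\|\su\|^2\qquad\text{whenever }\deg\su\le D .
\]
Apply \eqref{eq:cov} for each $\alpha,\beta$. We obtain, on $\mathcal E$,
\[
U^2\le C\sum_{\alpha,\beta,\phi}\pi_\rho\big(|X_\phi|^2\,\big|\cF_B\big)+C\Big(\frac{U^2}r+U+\log r\Big).
\]
For large $r$, the terms containing $U$ can be absorbed on the left. Taking expectations finishes the proof.
\end{proof}

\subsection{The current}
For $*\in\{\uparrow,\downarrow\}$, let
\[
f^*_x=j^*_x-J-k_2^2(h_{x+e_1}-h_x-\rho_1)-k_1^2(h_x-h_{x-e_2}-\rho_2).
\]

\begin{proposition}\label{pr:current}
For every $\eps>0$ and $\ell\ge1$, $\|E_{B_\ell}f^*_0\|_2\le C\ell^{-2+\eps}$.
\end{proposition}

\begin{proof}
We treat $*=\uparrow$; the other case is the same with up and down exchanged. We may assume $\ell$ large. Let $y=-e_2$, so that $\rb=\rb_y$ and $\rw=\rw_{y+a_1+a_2}$ are the left and right corners of the face $0$. Adding the diagonal $\rb\rw$ with weight $-1$ preserves the Kasteleyn sign condition. Hence
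\[
-K_\cG^{-1}(\rw,\rb)=Z(\cG\setminus\{\rw,\rb\})/Z(\cG).
\]

As in \cite{CF}, we relate this ratio to jumps. Take a covering of $\mathcal H\setminus\{\rw,\rb\}$. Either the top side of the face $0$ is a bead, or its two endpoints are matched with the left and right corners of the next face. Iterating, all dimers are forced up to the first bead above $0$, and likewise down to the first bead below. Delete the upper of these two beads and rematch the vertices along the faces from $0$ up to it. This gives a covering $\sigma^{\rm lo}$ of $\mathcal H$. Doing the same below gives $\sigma^{\rm hi}$. The two coverings differ by one jump across $0$, and this is a bijection onto such pairs. Each operation multiplies the weight by $k_1k_2$.

Now restrict to coverings compatible with the conditioning. The horizontal edges of column $0$ separate $\rb$ from $\rw$ in $\cG$. Counting vertices on the left shows that a covering of $\cG\setminus\{\rw,\rb\}$ uses one more of these edges than a covering of $\cG$. So at least one of the two beads lies in $\cG$. If the upper one does, pass to $\sigma^{\rm lo}$; otherwise pass to $\sigma^{\rm hi}$. Neither operation changes $\cF_B$. Therefore
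\[
-k_1k_2K^{-1}_\cG(\rw,\rb)=E_B\,\tilde\jmath .
\]
Here $\tilde\jmath$ counts the upward jumps across $0$ that end in $B$, and the downward jumps across $0$ that start above $B$ and end in $B$. We have $|\tilde\jmath-j_0^\uparrow|\le2\Delta_0\mathbf 1_{\Delta_0\ge\ell}$, which is exponentially small in $L^2$.

Up to this error and a constant $c_\rho$ independent of $\ell$, \eqref{eq:height} and \eqref{eq:det} now show that $-E_Bf^\uparrow_0$ equals
\begin{equation}\label{eq:combination}
k_1k_2\,g(y+a_1+a_2,y)+k_2^2k_1\,g(y+a_1,y)+k_1^2k_2\,g(y+a_2,y).
\end{equation}
Insert \eqref{eq:expansion}. The terms of order $U/r$ are multiples of
\[
\zeta_1\zeta_2+k_2^2\zeta_1+k_1^2\zeta_2=\zeta_1\zeta_2(1+\bar\zeta_2+\bar\zeta_1)=0
\]
or of its conjugate. So \eqref{eq:combination} is $O(Ur^{-2}+\ell^{-10})$ on $\mathcal E$. On $\mathcal E^c$, use $f_0^\uparrow\in L^4$ and H\"older's inequality. Altogether,
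\[
\|E_Bf_0^\uparrow-c_\rho\|_2\le C\ell^{-2+2\eps}\sqrt{\log\ell}+C\ell^{-5/2}.
\]
As $\pi_\rho(f_0^\uparrow)=0$, letting $\ell\to\infty$ gives $c_\rho=0$. Since $\eps$ is arbitrary, the claim follows.
\end{proof}

\subsection{Statistics of one column}

\begin{proposition}\label{pr:column}
Fix $\delta>0$. Let $Z=\sum_m\chi(m)(\delta^3_{(0,m)}-\rho_3)$, where $\chi:\Z\to[-1,1]$ is supported in $|m|\le\ell^{1-\delta}$. Then, uniformly in $\chi$ and in $|\vartheta|\le1/2$,
\[
\pi_\rho\big|E_{B_\ell}e^{i\vartheta Z}-\pi_\rho(e^{i\vartheta Z})\big|\longrightarrow0\qquad\text{as }\ell\to\infty .
\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be multiplication by $e^{i\vartheta\chi}-1$, and restrict all kernels to the segment $|m|\le\ell^{1-\delta}$ of column $0$. Then $\|\Lambda\sP\|\le1/2$. The determinantal formula gives
\[
E_Be^{i\vartheta Z}=\pi_\rho(e^{i\vartheta Z})\,\det\big(1+(1+\Lambda\sP)^{-1}\Lambda g\big).
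\]
Apply Proposition \ref{pr:kernel} with $\eps=\delta/2$. On $\mathcal E$, the matrix $g$ is a sum of boundedly many rank-one matrices with entries $O(U/r)$, plus a matrix with entries $O(\ell^{-10})$. Its trace norm is $O(U\ell^{-\delta/2}+\ell^{-8})$, which tends to zero in probability. So the determinant tends to $1$ in probability.
\end{proof}

\section{Transport along the characteristic}\label{sec:slow}

\begin{proof}[Proof of Theorem \ref{th:slow}]
Put $f=qf^\downarrow-pf^\uparrow$ and $\phi_u(x)=\varphi_s(x+vu-y)$. Then $\|\phi_u\|_{\ell^1}=1$ and $\|\phi_u\|_{\ell^2}\le C/s$. The drift of $\bar h_x$ is
\[
(q-p)\big[k_2^2(\bar h_{x+e_1}-\bar h_x)+k_1^2(\bar h_x-\bar h_{x-e_2})\big]+f_x .
\]
Summation by parts gives
\begin{equation}\label{eq:ito}
H^s(y,t)-H^s(y,0)=\mathcal M_t+\int_0^t\sum_xR_u(x)\bar h_x(u)\,du+\int_0^t\sum_x\phi_u(x)f_x(\sigma_u)\,du .
\end{equation}
Here $\mathcal M$ is the compensated sum of the jumps, and
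\[
R_u(x)=v\cdot\nabla\phi_u(x)+(q-p)\big[k_2^2(\phi_u(x-e_1)-\phi_u(x))+k_1^2(\phi_u(x)-\phi_u(x+e_2))\big].
\]

At most $2\Delta_x$ allowed jumps cross $x$, each of length at most $\Delta_x$. By Cauchy--Schwarz,
\[
\E\mathcal M_t^2\le2\int_0^t\sum_x\phi_u(x)^2\,\pi_\rho(\Delta_x^2)\,du\le Ct/s^2 .
\]

By the choice of $v$, the first-order terms of $R_u$ cancel, so $|R_u|\le Cs^{-4}$. Also $\sum_xR_u(x)=0$. By \eqref{eq:static}, the second term of \eqref{eq:ito} has norm at most $Cts^{-2}\sqrt{\log s}$.

For the last term, let $2^n\le s<2^{n+1}$ and write
\[
f_0=(f_0-E_{B_1}f_0)+\sum_{j=1}^n\big(E_{B_{2^{j-1}}}f_0-E_{B_{2^j}}f_0\big)+E_{B_{2^n}}f_0 .
\]
The $j$-th difference is annihilated by $E_{B_{2^j}}$. By Proposition \ref{pr:current}, its norm is at most $C2^{-j(2-\eps)}$. By Lemma \ref{le:KV}, it contributes at most $C2^{j\eps}\sqrt t/s$. The first bracket is treated in the same way, with $j=0$. The remainder contributes at most $t\|E_{B_{2^n}}f_0\|_2\le Cts^{-2+\eps}$. Sum these bounds and use $t/s^2\le\sqrt t/s$.
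\end{proof}

\section{Loss of memory below the diffusive scale}

\begin{proposition}\label{pr:memory}
Let $\Phi$, with $|\Phi|\le1$, depend only on the sides of the faces in a union of $k$ squares of radius $R\ge1$. Assume that $E_B\Phi\equiv0$ for some rectangle $B$ contained in this union. Let $\Psi$, with $|\Psi|\le1$, depend on finitely many edges at finitely many times not later than $t'$. Then, for $t>t'$,
\[
\big|\E[\Psi\,\Phi(\sigma_t)]\big|\le C\Big(\frac{kR}{\sqrt{t-t'}}\Big)^{1/4}.
\]
\end{proposition}

\begin{proof}
We may assume that $\Phi$ is real, and we rename $t-t'$ as $t$. By Lemma \ref{le:limit} and the Markov property, it suffices to bound $\|P_t\Phi\|_{L^2(\mu)}$ in the torus limit. We have $\frac d{ds}\|P_s\Phi\|^2=-2\cD(P_s\Phi)$. So for some $s\le t$, the function $G=P_s\Phi$ satisfies
\[
\cD(G)\le1/t,\qquad\|P_t\Phi\|\le\|G\|.
\]

Fix $\ell\ge1$, and let $E,E'$ be the conditional expectations given the variables $Y,Y'$ of Lemma \ref{le:info}. Given $Y$, the configuration consists of independent uniform configurations in disjoint rectangles of $2\ell-1$ columns. The Efron--Stein inequality and Lemma \ref{le:gap} give $\|G-EG\|\le C\ell/\sqrt t$. The same holds for $E'$ and for every translate $G_y$. Hence
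\begin{equation}\label{eq:slowfn}
\mu(G_y\,EE'G_y)\ge\|G\|^2-C\ell/\sqrt t .
\end{equation}

Run the stationary process from $\sigma_0$. Independently of the clocks, draw $\sigma'$ from $\mu$ conditioned on $Y=Y(\sigma_0)$. The left side of \eqref{eq:slowfn} is the expectation of $\Phi_y(\sigma_s)\gamma_y$, where $\gamma_y=(E'G_y)(\sigma')$. Note that $\gamma_y$ is a function of $Y'(\sigma')$, and $|\gamma_y|\le1$. The variables $\sigma_s$, $Y(\sigma_0)=Y(\sigma')$ and $Y'(\sigma')$ form a Markov chain, and $\sigma'$ has law $\mu$. By the data processing inequality,
\[
I\big(\sigma_s;Y'(\sigma')\big)\le I(Y;Y')=:I .
\]

Choose greedily $n\ge cMN/(kR)^2$ vectors $y$ for which the translated unions of squares have no edge in common. Each $\Phi_y$ then has mean zero given all the others. For deterministic $\gamma_y\in[-1,1]$ and $\vartheta>0$, the Azuma--Hoeffding lemma gives
\[
\mu\big(e^{\vartheta\sum_y\gamma_y\Phi_y}\big)\le e^{n\vartheta^2/2}.
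\]
Now apply the entropy inequality, comparing the joint law of $(\sigma_s,Y'(\sigma'))$ with the product of its marginals. With \eqref{eq:slowfn}, it yields
\[
\vartheta n\big(\|G\|^2-C\ell/\sqrt t\big)\le I+n\vartheta^2/2 .
\]
Optimize over $\vartheta$ and use Lemma \ref{le:info}. In the torus limit,
\[
\limsup\|P_t\Phi\|^2\le C\frac\ell{\sqrt t}+C\frac{kR}\ell .
\]
The claim is trivial unless $kR\le\sqrt t$. In that case take $\ell=\lceil(kR\sqrt t)^{1/2}\rceil$.
\end{proof}

\section{Proof of the limit theorem}\label{sec:proof}

We prove Theorem \ref{th:multi}. Write $X\approx X'$ if $\|X-X'\|_2=o(\sqrt{\log L})$. It is enough to find, in any sequence $L\to\infty$, a subsequence along which the conclusion holds. We pass to subsequences freely.

\subsection{Decomposition into scales}
Let $y_i=x_i+vt_i$. We may assume that
\[
\frac{\log(1+|y_i-y_j|)}{\log L}\to\kappa'_{ij},\qquad\frac{\log(1+|t_i-t_j|^{1/2})}{\log L}\to\kappa''_{ij},
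\]
so that $\kappa_{ij}=\max(\kappa'_{ij},\kappa''_{ij})$. Each of these three arrays satisfies the ultrametric inequality. Let $0=u_0<\dots<u_{\bar l}$ be all their values, and fix $\eps>0$ much smaller than the gaps between them. For $1\le l\le\bar l$, put
\[
Z_l(y,t)=H^{L^{u_{l-1}+\eps}}(y,t)-H^{L^{u_l-\eps}}(y,t).
\]
By Lemma \ref{le:average}, $Z_l$ has variance $(s_l+o(1))\log L$, where $s_l=(u_l-u_{l-1}-2\eps)/(2\pi^2)$. The same lemma controls the omitted scales, and gives
\begin{equation}\label{eq:telescope}
\bar h_{x_i}(t_i)=\sum_lZ_l(y_i,t_i)+H^{L^{u_{\bar l}+\eps}}(y_i,t_i)+O_{L^2}\big(\sqrt{\eps\log L}\big).
\end{equation}

Let $s=L^u$ with $u\ge u_l+\eps$. By Theorem \ref{th:slow}, stationarity and Lemma \ref{le:average},
\begin{equation}\label{eq:move}
H^s(y,t)\approx H^s(y',t')\qquad\text{if }|y-y'|+|t-t'|^{1/2}\le L^{u_l+o(1)}.
\end{equation}
Since $\sum c_i=0$, the terms $H^{L^{u_{\bar l}+\eps}}$ in \eqref{eq:telescope} cancel from $\sum_ic_i\bar h_{x_i}(t_i)$, up to $\approx$.

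A \emph{node} $\fn=(l,\mathcal C)$ consists of a level $l\ge1$ and a class $\mathcal C$ of the equivalence relation $\kappa_{ij}\le u_{l-1}$. Choose $i\in\mathcal C$ and put
\[
y_\fn=y_i,\qquad t_\fn=\min\{t_j:\kappa''_{ij}\le u_{l-1}\},\qquad Z_\fn=Z_l(y_\fn,t_\fn),\qquad c_\fn=\sum_{j\in\mathcal C}c_j .
\]
By \eqref{eq:move}, $Z_l(y_j,t_j)\approx Z_\fn$ for all $j\in\mathcal C$. Hence
\begin{equation}\label{eq:nodes}
\sum_ic_i\bar h_{x_i}(t_i)=\sum_\fn c_\fn Z_\fn+O_{L^2}\big(\sqrt{\eps\log L}\big).
\end{equation}
We may assume that the order of the times $t_\fn$, including ties, does not depend on $L$. For a node $\fn$ of level $l$, with representative $i$, two separation properties hold.
\begin{enumerate}
\item[(a)] If $t_{\fn'}<t_\fn$, then $t_\fn-t_{\fn'}\ge L^{2u_l-o(1)}$. Indeed, $t_{\fn'}=t_j$ for some $j$, and the minimality of $t_\fn$ forces $\kappa''_{ij}\ge u_l$.
\item[(b)] If $\fn'\ne\fn$ has level $l$ and $t_{\fn'}=t_\fn$, then $|y_\fn-y_{\fn'}|\ge L^{u_l-o(1)}$. Indeed, its representative $i'$ has $\kappa''_{ii'}\le u_{l-1}$ and $\kappa_{ii'}\ge u_l$.
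\end{enumerate}

\subsection{Independence of the nodes}
Fix real numbers $\xi_\fn$, and let $W_\fn=\exp(i\xi_\fn Z_\fn/\sqrt{\log L})$. We claim that for every set $\mathcal S$ of nodes,
\begin{equation}\label{eq:product}
\E\prod_{\fn\in\mathcal S}W_\fn\longrightarrow\prod_{\fn\in\mathcal S}e^{-\xi_\fn^2s_{l(\fn)}/2}.
\end{equation}
We argue by induction on $|\mathcal S|$. Let $t$ be the latest time in $\mathcal S$. Among the nodes of $\mathcal S$ with time $t$, let $\fn$ have the lowest level $l$, and let $l^*$ be the highest level. Let $B$ be the square of radius $\ell=\lfloor L^{u_l-\eps/2}\rfloor$ centred at a face nearest to $y_\fn-vt$.

\emph{The node $\fn$.} Replace the two averages in $Z_\fn$ by uniform averages over vertical segments starting at the centre of $B$, of lengths $a=\lfloor L^{u_{l-1}+\eps}\rfloor$ and $b=\lfloor L^{u_l-\eps}\rfloor$. By Lemma \ref{le:average}, the result $Z$ satisfies $Z\approx Z_\fn$. Up to translation, $Z$ has the form in Proposition \ref{pr:column}, with
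\[
\chi(m)=\mathbf 1_{m\ge1}\big[(1-m/a)_+-(1-m/b)_+\big].
\]
Also $b\le\ell^{1-\delta}$ for some $\delta>0$. That proposition and Lemma \ref{le:clt} give
\begin{equation}\label{eq:condclt}
E_BW_\fn\longrightarrow e^{-\xi_\fn^2s_l/2}\qquad\text{in }L^1 .
\end{equation}

\emph{The other nodes at time $t$.} By (b), those of level $l$ are $\cF_B$-measurable. A node $\fn'$ of higher level has $Z_{\fn'}=\sum_xw(x)\bar h_x(t)$, with $\sum w=0$ and $|w|\le CL^{-2u_l-2\eps}$. Move the part of $w$ lying in $B$ to one face adjacent to $B$. The resulting variable is $\cF_B$-measurable. By \eqref{eq:static}, it differs from $Z_{\fn'}$ by $O(L^{-3\eps}\sqrt{\log L})$ in $L^2$. Let $\tilde W$ be the product of the $W_{\fn'}$ over the nodes $\fn'\ne\fn$ of $\mathcal S$ with time $t$, after this modification.

The function $\Phi=(W_\fn-E_BW_\fn)\tilde W$ is bounded by $2$ and satisfies $E_B\Phi\equiv0$. It depends on boundedly many squares of radius $R=CL^{u_{l^*}-\eps/2}$, one of which contains $B$. Let $\Psi$ be the product of the $W_{\fn'}$ over the earlier nodes of $\mathcal S$. By (a), applied to a node of level $l^*$, their times precede $t$ by at least $L^{2u_{l^*}-o(1)}$. Proposition \ref{pr:memory} gives $\E[\Psi\,\Phi(\sigma_t)]\to0$. If there are no earlier nodes, this expectation is exactly zero.

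Together with \eqref{eq:condclt}, this reduces \eqref{eq:product} for $\mathcal S$ to the same statement for $\mathcal S\setminus\{\fn\}$. The claim follows.

\subsection{Conclusion}
By \eqref{eq:product}, the variables $Z_\fn/\sqrt{\log L}$ converge to independent Gaussians of variances $s_{l(\fn)}$. Their second moments converge too, so their squares are uniformly integrable. Hence $\sum_\fn c_\fn Z_\fn/\sqrt{\log L}$ converges, with its variance, to a Gaussian of variance $\sum_\fn c_\fn^2s_{l(\fn)}$. As $\eps\to0$, this variance tends to
\[
\frac1{2\pi^2}\sum_{i,j}c_ic_j\sum_{l:\,u_{l-1}\ge\kappa_{ij}}(u_l-u_{l-1})
=\frac1{2\pi^2}\sum_{i,j}c_ic_j(u_{\bar l}-\kappa_{ij})=-\frac1{2\pi^2}\sum_{i,j}c_ic_j\kappa_{ij}.
\]
In view of \eqref{eq:nodes}, Theorem \ref{th:multi} is proved, and with it Theorem \ref{th:one}. \qed

\appendix
\section{Auxiliary equilibrium estimates}

\begin{lemma}\label{le:green}
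There are smooth functions $\Gamma_{\pm1}$ on $\R^2$ such that $\Gamma(x)=\sum_\alpha e^{i\alpha\theta^*\cdot x}\Gamma_\alpha(x)$ on $\Z^2$, and $|\nabla^j\Gamma_\alpha(x)|\le C_j(1+|x|)^{-1-j}$ for all $j\ge0$.
\end{lemma}

\begin{proof}
Choose smooth, compactly supported $\omega_{\pm1}$ such that the functions $\omega_\alpha(\theta-\alpha\theta^*+2\pi n)$, $\alpha=\pm1$, $n\in\Z^2$, form a partition of unity. We can require that $0$ is the only zero of $P(\alpha\theta^*+\cdot)$ on the support of $\omega_\alpha$. Put
\[
\Gamma_\alpha(x)=\int_{\R^2}e^{i\theta\cdot x}\frac{\omega_\alpha(\theta)}{P(\alpha\theta^*+\theta)}\frac{d\theta}{4\pi^2}.
\]
The zero is simple, so the $j$-th derivatives of the fraction are $O(|\theta|^{-1-j})$. Cut it smoothly into dyadic pieces $|\theta|\asymp2^{-n}$. By integration by parts, each piece contributes at most $C_j2^{-n(1+j)}(1+2^{-n}|x|)^{-j-2}$ to $\nabla^j\Gamma_\alpha$. Now sum over $n$.
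\end{proof}

Call a probability measure on $\Z^2$ an \emph{$s$-average at $y$} if it is supported within distance $Cs$ of $y$, and gives mass at most $C\varrho/s$ to every ball of radius $\varrho\ge1$. Examples are $\varphi_s(\cdot-y)$, the uniform measure on a vertical segment of length $s$, and a point mass when $s=1$.

\begin{lemma}\label{le:average}
Let $1\le s\le s'\le L^C$. Let $w$ be an $s$-average and $w'$ an $s'$-average, at points within distance $Cs'$ of each other. Then
\[
\Var_{\pi_\rho}\Big(\sum_x(w(x)-w'(x))h_x\Big)=\frac1{2\pi^2}\log\frac{s'}s+o(\log L).
\]
\end{lemma}

\begin{proof}
With $\tilde w=w-w'$, the variance equals $-\frac12\sum_{x,x'}\tilde w(x)\tilde w(x')\Var(h_x-h_{x'})$. By \eqref{eq:static}, we may replace $\Var(h_x-h_{x'})$ by $\pi^{-2}\log(1+|x-x'|)$, at cost $o(\log L)$. The bound on the mass of balls shows that the mean of this logarithm is $\log s+O(1)$ under $w\otimes w$. Under $w\otimes w'$ and $w'\otimes w'$, it is $\log s'+O(1)$.
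\end{proof}

The last lemma is a standard cumulant bound for projection kernels; compare \cite{BD}.

\begin{lemma}\label{le:clt}
Let $Z=\sum_m\chi(m)(\delta^3_{(0,m)}-\rho_3)$, with $\chi:\Z\to[-1,1]$ finitely supported. There are absolute constants $c,C$ such that, for complex $|z|\le c$,
\[
\Big|\log\pi_\rho(e^{zZ})-\frac{z^2}2\Var Z\Big|\le C|z|^3\Var Z .
\]
\end{lemma}

\begin{proof}
We have $\Var Z=\|(1-\sP)\chi\sP\|_{\rm HS}^2=\frac12\|[\chi,\sP]\|_{\rm HS}^2$. Also $\pi_\rho(e^{zZ})$ is the determinant, on the range of $\sP$, of $V(z)=e^{-z\sP\chi\sP}\sP e^{z\chi}\sP$. Now
\[
V'(z)=e^{-z\sP\chi\sP}\,\sP\chi(1-\sP)\cdot(1-\sP)e^{z\chi}\sP .
\]
Comparing entries, $\|[e^{z\chi},\sP]\|_{\rm HS}\le|z|e^{|z|}\|[\chi,\sP]\|_{\rm HS}$. On a small fixed disc, $V(z)-1$ therefore has trace norm at most $C\Var Z$, and operator norm at most $1/2$. So $\log\det V(z)$ is analytic there and bounded by $C\Var Z$. Cauchy's estimates give the claim.
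\end{proof}

\begin{thebibliography}{99}
\bibitem{BS} M. Bal\'azs, T. Sepp\"al\"ainen, \emph{Order of current variance and diffusivity in the asymmetric simple exclusion process}, Ann. of Math. 171 (2010).
\bibitem{BCF} A. Borodin, I. Corwin, P. L. Ferrari, \emph{Anisotropic $(2+1)$d growth and Gaussian limits of $q$-Whittaker processes}, Probab. Theory Related Fields 172 (2018).
\bibitem{BCT} A. Borodin, I. Corwin, F. L. Toninelli, \emph{Stochastic heat equation limit of a $(2+1)$d growth model}, Comm. Math. Phys. 350 (2017).
\bibitem{BF} A. Borodin, P. L. Ferrari, \emph{Anisotropic growth of random surfaces in $2+1$ dimensions}, Comm. Math. Phys. 325 (2014).
\bibitem{BD} J. Breuer, M. Duits, \emph{The Nevai condition and a local law of large numbers for orthogonal polynomial ensembles}, Adv. Math. 265 (2014).
\bibitem{CET} G. Cannizzaro, D. Erhard, F. Toninelli, \emph{The stationary AKPZ equation: logarithmic superdiffusivity}, Comm. Pure Appl. Math. 76 (2023).
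\bibitem{CGT} G. Cannizzaro, H. Giles, F. Toninelli, \emph{The dynamical bead model}, arXiv:2610.25348.
\bibitem{CF} S. Chhita, P. L. Ferrari, \emph{A combinatorial identity for the speed of growth in an anisotropic KPZ model}, Ann. Inst. Henri Poincar\'e D 4 (2017).
\bibitem{CFT} S. Chhita, P. L. Ferrari, F. L. Toninelli, \emph{Speed and fluctuations for some driven dimer models}, Ann. Inst. Henri Poincar\'e D 6 (2019); arXiv:1705.07641.
\bibitem{FF} P. A. Ferrari, L. R. G. Fontes, \emph{Current fluctuations for the asymmetric simple exclusion process}, Ann. Probab. 22 (1994).
\bibitem{Fer} P. L. Ferrari, \emph{Slow decorrelations in Kardar--Parisi--Zhang growth}, J. Stat. Mech. (2008).
\bibitem{GJ} P. Gon\c calves, M. Jara, \emph{Nonlinear fluctuations of weakly asymmetric interacting particle systems}, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{K} R. Kenyon, \emph{Lectures on dimers}, arXiv:0910.3129.
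\bibitem{KOS} R. Kenyon, A. Okounkov, S. Sheffield, \emph{Dimers and amoebae}, Ann. of Math. 163 (2006).
\bibitem{KV} C. Kipnis, S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986).
\bibitem{LT} B. Laslier, F. L. Toninelli, \emph{How quickly can we sample a uniform domino tiling of the $2L\times2L$ square via Glauber dynamics?}, Probab. Theory Related Fields 161 (2015).
\bibitem{T} F. L. Toninelli, \emph{A $(2+1)$-dimensional growth process with explicit stationary measures}, Ann. Probab. 45 (2017). Numbering refers to arXiv:1503.05339.
\bibitem{Wilson} D. B. Wilson, \emph{Mixing times of lozenge tiling and card shuffling Markov chains}, Ann. Appl. Probab. 14 (2004).
\bibitem{Wolf} D. E. Wolf, \emph{Kinetic roughening of vicinal surfaces}, Phys. Rev. Lett. 67 (1991).
\end{thebibliography}

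\end{document}
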